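\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb, mathtools, microtype}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoreminum}{Theorem}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{question*}{Question}

\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\pos}{pos}

\title{Integrable and bounded orbit equivalence for $\Zb^d$-actions}
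\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that integrably orbit equivalent free ergodic $\Zb^d$-actions are boundedly orbit equivalent, giving a version of Belinskaya's theorem in every rank. Neither a sublinear integrability condition nor even Kakutani equivalence suffices for this conclusion. For $d\ge2$, one bounded orbit equivalence class contains all free odometers and the generic action.
\end{abstract}

\maketitle

\section{Introduction}

The orbits of a probability measure preserving (p.m.p.) action of an amenable group carry very little information on their own. By the theorems of Dye \cite{Dye59} and Ornstein and Weiss \cite{OW80}, the free ergodic actions of countably infinite amenable groups form a single orbit equivalence class. \emph{Quantitative orbit equivalence} recovers information by limiting how much the geometry of the orbits may be distorted, usually through an integrability condition on the cocycles. Suitable conditions of this kind detect the entropy of the action \cite{Aus16,KL24} and the isoperimetric profile of the group \cite{DKLMT22}.

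One thus obtains a scale of relations, with bounded orbit equivalence at the top. For single transformations, the upper part of the scale was determined by Belinskaya \cite{Bel68} (see \cite{Slu26} for an analogue for flows).

\begin{theoreminum}\label{thm: Belinskaya}
Integrably orbit equivalent ergodic p.m.p.\ transformations are flip-conjugate.
\end{theoreminum}

This contains two assertions: all conditions between $L^1$ and $L^\infty$ define the same relation, and that relation is conjugacy up to an automorphism of the group. The second assertion is false for $\Zb^d$ with $d\ge2$, and much less is known there than for $\Zb$. The closest results are the following (the terminology is explained in Section~\ref{sec: prelim}).

\begin{theoreminum}\label{thm: prev results}
The following hold for free ergodic p.m.p.\ actions.
\begin{itemize}
\item For $d\ge2$, bounded orbit equivalence of $\Zb^d$-actions preserves neither discrete spectrum nor mixing \cite{FF86}.
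\item Integrably orbit equivalent $\Zb^d$-actions are Kakutani equivalent \cite{Aus16}.
\item Theorem~\ref{thm: Belinskaya} fails under every sublinear integrability condition \cite{CJLMT23}. In fact, sub-$L^1$-orbit equivalence does not distinguish between $\Zb$-odometers \cite{NP25}, or even between rank-one transformations \cite{CP26}.
\end{itemize}
\end{theoreminum}

Naryshkin and Petrakos asked whether an odometer of $\Zb^n$ and an odometer of $\Zb^m$ are always sub-$(L^{m/n},L^{n/m})$-orbit equivalent \cite[Problem~3.6]{NP25}. Jiao \cite{Jia26} gave a negative answer for $n\ne m$ and left the case $n=m\ge2$ open. That case belongs to a more basic question.

\begin{question*}
Which integrability conditions define different relations between $\Zb^d$-actions, and how do these relations compare with Kakutani equivalence?
\end{question*}

Our main result is that the first assertion in Belinskaya's theorem holds in every rank, for all free ergodic actions.

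\begin{theoremi}[Theorem~\ref{thm: main with U}]\label{thm: A}
Let $d\ge1$ and let $\phi$ be an integrable orbit equivalence between two free ergodic p.m.p.\ actions of $\Zb^d$. Then for every $\eps>0$ there is a bounded orbit equivalence between them that agrees with $\phi$ outside a set of measure $\eps$.
\end{theoremi}

Thus $L^p$-orbit equivalence of $\Zb^d$-actions does not depend on $p\in[1,\infty]$. In particular it is transitive, which is not apparent from the definition. The statement does not extend to pairs of nilpotent groups, which can have integrably orbit equivalent actions without being quasi-isometric \cite{DLIT25,Sha04}.

Theorem~\ref{thm: A} lets us build bounded orbit equivalences from $L^1$ estimates alone. We use this to settle the remaining case of the problem of Naryshkin and Petrakos, with $L^\infty$ in place of sub-$L^1$.

\begin{theoremi}[Theorem~\ref{thm: rearrangeable} and Lemma~\ref{lem: examples}]\label{thm: B}
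Let $d\ge2$. All free ergodic $\Zb^d$-actions with discrete spectrum, and in particular all free $\Zb^d$-odometers, are boundedly orbit equivalent to one another. Their class is comeager in the space of p.m.p.\ actions of $\Zb^d$.
\end{theoremi}

Theorem~\ref{thm: A} also lets us rule out integrable orbit equivalences by arguments about bi-Lipschitz maps. We use this to show that its hypothesis is optimal, and that the implication from \cite{Aus16} above cannot be reversed.

\begin{theoremi}[Theorem~\ref{thm: optimal}]\label{thm: C}
Let $d\ge2$ and let $\omega$ be a non-decreasing sublinear function. There are continuum many free ergodic $\Zb^d$-actions such that any two are $\omega$-orbit equivalent and evenly Kakutani equivalent, but no two are integrably orbit equivalent.
\end{theoremi}

We now describe the proof of Theorem~\ref{thm: A}. On each orbit, $\phi$ is a bijection of $\Zb^d$ with integrable gradient. Lipschitz truncation, as in \cite{AF84}, replaces it by a bi-Lipschitz homeomorphism of $\Rb^d$. This step is essentially the passage to Kakutani equivalence in \cite{Aus16}. The difficulty is that the new map does not preserve volume, so it need not be close to any bijection of lattices. Bounded densities are not always Jacobians of bi-Lipschitz maps \cite{BK98,McM98}, and our correction must moreover be equivariant.

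The main new step, Lemma~\ref{lem: routing}, carries the displaced mass back along paths with controlled congestion. By the isoperimetric inequality, moving a cluster of $s^d$ points a distance $R$ contributes at least about $Rs^{d-1}$ to the $L^1$ norm of the gradient. This is also the volume of a tube of length $R$ through which the cluster can pass, so integrability provides exactly the room needed for such tubes. The same balance of exponents occurs in branched transport \cite{Xia03}. Once the paths are available, Moser's method \cite{Mos65} corrects the volume, and the integral flows of Marks and Unger \cite{MU17} bring us back to the lattice.

\section{Preliminaries}\label{sec: prelim}

We write $|\cdot|$ for the supremum norm on $\Rb^d$, $B(t,r)$ for its closed balls, and $e_1,\dots,e_d$ for the standard basis. We put $[N]=\{0,\dots,N-1\}$. Actions are p.m.p.\ actions of $\Zb^d$ on standard probability spaces, and null sets are discarded without mention.

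\subsection{Quantitative orbit equivalence}

A free action $T$ on $(X,\mu)$ gives each orbit the metric $d_T(x,T^vx)=|v|$. The \emph{full group} $[T]$ consists of the measurable bijections of $X$ that map each orbit onto itself. They automatically preserve $\mu$.

An \emph{orbit equivalence} from $T$ to a free action $S$ on $(Y,\nu)$ is a measure isomorphism $\phi\colon X\to Y$ that maps orbits onto orbits. Its \emph{cocycles} are given by
\[
\phi(T^vx)=S^{\lambda(v,x)}\phi(x),\qquad \phi^{-1}(S^vy)=T^{\kappa(v,y)}\phi^{-1}(y).
\]

\begin{definition}
Let $\omega\colon\Zb_{\ge0}\to\Rb_{\ge0}$ be non-decreasing. We call $\phi$
\begin{itemize}
\item an \emph{$\omega$-orbit equivalence} if $\omega(|\lambda(e_i,\cdot)|)$ and $\omega(|\kappa(e_i,\cdot)|)$ are integrable for all $i$;
\item an \emph{$L^p$-orbit equivalence} if $\lambda(e_i,\cdot)$ and $\kappa(e_i,\cdot)$ lie in $L^p$ for all $i$, and \emph{integrable} or \emph{bounded} when $p=1$ or $p=\infty$, respectively;
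\item an \emph{even Kakutani equivalence} \cite{dJR84} if for every $\eps>0$ there are $N$ and a set $A$ with $\mu(A)>1-\eps$ such that $|\lambda(v,x)-v|\le\eps|v|$ whenever $x,T^vx\in A$ and $|v|\ge N$.
\end{itemize}
The function $\omega$ is \emph{sublinear} if $\omega(n)/n\to0$. Two actions are \emph{sub-$L^1$-orbit equivalent} if they are $\omega$-orbit equivalent for every sublinear $\omega$.
\end{definition}

An orbit equivalence is bounded exactly when its restrictions to the orbits are bi-Lipschitz with a common constant. Hence bounded orbit equivalence is transitive.

\subsection{\texorpdfstring{$\Zb^d$}{Zd}-odometers}

A decreasing sequence of finite index subgroups $\Gamma_n\le\Zb^d$ defines an \emph{odometer}, the translation action on $\varprojlim\Zb^d/\Gamma_n$. It is uniquely ergodic, it has discrete spectrum, and it is free when $\bigcap_n\Gamma_n=\{0\}$. If $\Gamma_n=q_n\Zb^d$ and $n!$ divides $q_n$, we obtain the \emph{universal} odometer, whatever the choice of $(q_n)$.

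\subsection{Analysis along orbits}

Let $T$ be free and ergodic. We identify the orbit of $x$ with $\Zb^d\subseteq\Rb^d$ through $v\mapsto T^vx$. A set $A\subseteq X$ then becomes $A_x=\{v:T^vx\in A\}$, which is non-empty if $\mu(A)>0$.

A measurable family $(a_x)_{x\in X}$ of objects on $\Rb^d$, such as sets, functions, vector fields or systems of paths, is \emph{stationary} if $a_{T^vx}$ is the translate of $a_x$ by $-v$. We often omit the subscript $x$. Every choice below is made either by a translation invariant rule, with ties broken lexicographically, or by taking a Borel maximal independent set in a locally finite Borel graph on $X$, which always exists \cite{KST99}. This ensures measurability and stationarity.

For a function $u$ on $\Zb^d$, put $|\nabla u|(v)=\sum_i|u(v+e_i)-u(v)|$. For a function $F$ on $X$, put $|\nabla_TF|=\sum_i|F\circ T^{e_i}-F|$, and let $\Per_T(E)=\int|\nabla_T1_E|\,d\mu$. If $Q$ is a ball of radius $r\ge1$ in $\Zb^d$ and $u_Q$ is the mean of $u$ on $Q$, the Poincar\'e inequality reads
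\begin{equation}\label{eq: Poincare}
\sum_Q|u-u_Q|\le C_d\,r\sum_Q|\nabla u|.
\end{equation}
Summing it over dyadic radii gives the standard pointwise estimate (cf.\ \cite{Haj96})
\begin{equation}\label{eq: pointwise}
|u(v)-u(w)|\le C_d\,|v-w|\bigl(|\nabla u|^*(v)+|\nabla u|^*(w)\bigr),
\end{equation}
where $F^*(v)$ is the supremum of the means of $F$ over balls centered at $v$. For $0\le F\in L^1(X)$, with means taken along orbits, Wiener's maximal inequality states that $\mu\{F^*>a\}\le C_d\|F\|_1/a$.

An $L$-Lipschitz map $u$ from a non-empty subset of $\Rb^d$ to $\Rb^d$ has the $L$-Lipschitz \emph{McShane extension}, with coordinates $t\mapsto\inf_v(u_i(v)+L|t-v|)$. This operation commutes with translations of both the domain and the range.

Finally, join $x$ to $T^vx$ whenever $|v|=1$. A \emph{flow} is an antisymmetric real function on the oriented edges of this graph. Its \emph{divergence} at $x$ is its sum over the edges leaving $x$.

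\begin{lemma}[{\cite[Lemma~5.4]{MU17}}]\label{lem: MU}
Let $d\ge2$ and let $T$ be a free Borel action of $\Zb^d$. For every Borel flow with integer-valued divergence, there is an integer-valued Borel flow with the same divergence that differs from it by at most $3^d$ on each edge.
\end{lemma}

\section{The main result}\label{sec: main}

In this section $T$ and $S$ are free ergodic actions on $(X,\mu)$, and the identity is an integrable orbit equivalence from $T$ to $S$ with cocycles $\lambda$ and $\kappa$. Any integrable orbit equivalence takes this form after the two spaces are identified. Constants $C$ may depend on $T$ and $S$, but not on $x$, on a point of $\Rb^d$, or on a scale.

\begin{definition}\label{def: adapted}
Put $f_x=\lambda(\cdot,x)$, a bijection of $\Zb^d$ fixing $0$. A measurable family of maps $g_x$ from $\Zb^d$ or $\Rb^d$ to $\Rb^d$ is \emph{adapted} if
\[
g_{T^vx}(t)=g_x(t+v)-f_x(v)\qquad\text{for all }v\in\Zb^d.
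\]
\end{definition}

The family $f$ is adapted by the cocycle identity. Adapted families of bijections $k_x\colon\Zb^d\to\Zb^d$ correspond to elements $U\in[T]$ through
\begin{equation}\label{eq: U and k}
UT^vx=S^{k_x(v)}x.
\end{equation}
Such a $U$ is a bounded orbit equivalence from $T$ to $S$ exactly when the $k_x$ are uniformly bi-Lipschitz. We will construct such a family.

Let $M$ be the matrix given by $Me_i=\int\lambda(e_i,x)\,d\mu(x)$.

\begin{lemma}\label{lem: truncation}
For every $\eps>0$ there is an adapted family $g\colon\Rb^d\to\Rb^d$ such that $g-M$ is $\eps$-Lipschitz. Moreover, $M$ is invertible.
\end{lemma}

\begin{proof}
The family $\bar f(v)=N^{-d}\sum_{w\in[N]^d}f(v+w)$ is adapted, and $u=\bar f-M$ satisfies
\[
u_x(v+e_i)-u_x(v)=N^{-d}\sum_{w\in[N]^d}\lambda(e_i,T^wT^vx)-Me_i.
\]
Thus $|\nabla u_x|(v)=F_N(T^vx)$, where $\|F_N\|_1\to0$ by the mean ergodic theorem. For large $N$, the maximal inequality and \eqref{eq: pointwise} give a set $A$ of positive measure such that $u_x$ is $\eps$-Lipschitz on $A_x$. Let $g_x$ be the sum of $M$ and the McShane extension of $u_x|_{A_x}$. This family is adapted.

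We have $|g_x(v)-f_x(v)|=|g_{T^vx}(0)|$. By the ergodic theorem, there is $R$ such that $|g(v)-f(v)|\le R$ for at least half of the lattice points of $B(0,r)$, once $r$ is large. These points are mapped injectively by $f$ into the $(R+|g(0)|+\eps r)$-neighborhood of $MB(0,r)$. If $M$ were singular and $\eps\le1$, this neighborhood would contain at most $C\eps r^d$ lattice points for large $r$, with $C$ independent of $\eps$. For small $\eps$ this is a contradiction.
\end{proof}

Put $K=2\max(\|M\|,\|M^{-1}\|,1)$. The sum of $M$ and any $1/K$-Lipschitz map is a $K$-bi-Lipschitz homeomorphism of $\Rb^d$. We fix $g$ as in Lemma~\ref{lem: truncation} for $\eps=1/(C_0K)$, where $C_0\ge3$ is the constant, depending only on $d$, that appears in \eqref{eq: smoothing} below. We also put
\[
h=g^{-1}\circ f\colon\Zb^d\to\Rb^d.
\]
Since $f$ and $g$ are both adapted, the vector field $h(v)-v$ is stationary. It need not be integrable.

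The next lemma is a measured form of Gustin's boxing inequality \cite{Gus60}. It holds for every free action, and we will apply it to both $T$ and $S$.

\begin{lemma}\label{lem: boxing}
Let $E\subseteq X$ be measurable and let $R\ge1$ be an integer. There are a measurable set $Z\subseteq X$ and a measurable function $s\colon Z\to\{1,\dots,4R\}$ such that every $x\in E$ satisfies $d_T(x,z)\le s(z)$ for some $z\in Z$, and
\[
R\int_Zs^{d-1}\,d\mu\le C_d\bigl(R\Per_T(E)+\mu(E)\bigr).
\]
\end{lemma}

\begin{proof}
For $x\in E$, let $j(x)$ be the largest $j\in\{0,\dots,R\}$ such that $E$ contains at least half of the $d_T$-ball of radius $j$ around $x$. Let $Q(x)$ be the ball of radius $j(x)+1$ around $x$. Then
\begin{equation}\label{eq: one box}
(j(x)+1)^{d-1}\le C_d\sum_{Q(x)}\bigl(|\nabla_T1_E|+R^{-1}1_E\bigr).
\end{equation}
Indeed, if $j(x)=R$ the second summand suffices. Otherwise the proportion of $E$ in $Q(x)$ lies between $3^{-d}/2$ and $1/2$, and we apply \eqref{eq: Poincare} to $1_E$.

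For $j=R,R-1,\dots,0$ in turn, choose a maximal family of balls $Q(x)$ with $j(x)=j$ that are disjoint from each other and from all balls chosen earlier. Let $Z$ be the set of chosen centers and put $s=2(j+1)$. Every $Q(x)$ meets a chosen ball of at least the same radius, which gives the covering property. Since the chosen balls are disjoint, integrating \eqref{eq: one box} over $Z$ gives the estimate.
\end{proof}

\begin{lemma}\label{lem: routing}
There is a stationary system of paths $(\gamma_v)_{v\in\Zb^d}$ in $\Rb^d$, where $\gamma_v$ goes from $v$ to $h(v)$ and consists of two segments, such that the numbers
\[
N(t,r)=\#\{v\in\Zb^d:\gamma_v\cap B(t,r)\ne\emptyset\}
\]
satisfy $\sup_{r\ge1}r^{-d}N(0,r)<\infty$ almost surely.
\end{lemma}

\begin{proof}
\emph{Step 1: sorting the points by their displacement.}
Put $W(x)=|g_x^{-1}(0)|$, so that $W(T^vx)=|h_x(v)-v|$. Taking $v=e_i$, and then $v=\kappa(e_i,x)$, for which $f_x(v)=e_i$, we get
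\begin{align*}
|W(T^{e_i}x)-W(x)|&\le K|\lambda(e_i,x)|+1,\\
|W(S^{e_i}x)-W(x)|&\le K+|\kappa(e_i,x)|.
\end{align*}
Writing $\Per=\Per_T+\Per_S$, we therefore have
\[
\int_0^\infty\Per(\{W\ge t\})\,dt=\int_X\bigl(|\nabla_TW|+|\nabla_SW|\bigr)\,d\mu<\infty.
\]
Hence there are $t_k\in(2^{k-1},2^k)$, for $k\ge0$, with $\sum_k2^k\Per(\{W\ge t_k\})<\infty$. The sets $E_0=\{W<t_0\}$ and $E_k=\{t_{k-1}\le W<t_k\}$ partition $X$. We have $W<2^k$ on $E_k$, and $\sum_k2^k\Per(E_k)<\infty$.

Apply Lemma~\ref{lem: boxing} to $E_k$ with $R=2^k$, once for $T$ and once for $S$. This gives pairs $(Z_k,s_k)$ and $(Z_k',s_k')$ with
\begin{equation}\label{eq: total volume}
\sum_{k\ge0}2^k\Bigl(\int_{Z_k}s_k^{d-1}\,d\mu+\int_{Z_k'}(s_k')^{d-1}\,d\mu\Bigr)<\infty.
\end{equation}

\emph{Step 2: the paths.}
We now work in one orbit, and view all these sets as subsets of $\Zb^d$ by means of $T$. Let $\mathcal N_k\subseteq\Zb^d$ be a stationary maximal set of points at mutual distances greater than $2^k$. For $v\in E_k$, let $c(v)$ be the nearest point of $\mathcal N_k$, so that $|c(v)-v|\le2^k$. Define
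\[
\gamma_v=[v,c(v)]\cup[c(v),h(v)].
\]

To count these paths we introduce \emph{tubes}. A tube $\tau$ has an axis, which is a segment, and a radius $s_\tau\ge1$. The tubes of level $k$ are the following, counted with multiplicity:
\begin{itemize}
\item for $z\in Z_k$ and $c\in\mathcal N_k\cap B(z,5K2^k)$, the tube with axis $[z,c]$ and radius $s_k(z)$;
\item for $z\in Z_k'$ and $c\in\mathcal N_k\cap B(h(z),5K2^k)$, the tube with axis $[h(z),c]$ and radius $Ks_k'(z)$.
\end{itemize}
Each $z$ gives rise to at most $C$ tubes of level $k$.

Let $v\in E_k$. There is $z\in Z_k$ with $|v-z|\le s_k(z)$, and we charge the first segment of $\gamma_v$ to the tube with axis $[z,c(v)]$. There is also $z'\in Z_k'$ with $|f(v)-f(z')|\le s_k'(z')$, and hence $|h(v)-h(z')|\le Ks_k'(z')$. We charge the second segment to the tube with axis $[h(z'),c(v)]$. Both tubes exist, because $s_k,s_k'\le4\cdot2^k$ and $|h(v)-v|<2^k$. At most $(3s_\tau)^d$ segments are charged to a tube $\tau$, and all of them lie within distance $s_\tau$ of its axis.

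\emph{Step 3: counting.}
Let $\tau^+$ be the set of lattice points within distance $3s_\tau$ of the axis of $\tau$. If $\tau$ has level $k$, then $\#\tau^+\le C2^ks_\tau^{d-1}$. Let $\Theta(x)$ be the number of tubes, of all levels, with $0\in\tau^+$. Let each $z$ send a unit of mass to every point of $\tau^+$, for each of its tubes $\tau$. Since $\mu$ is invariant, the expected mass received equals the expected mass sent. By \eqref{eq: total volume}, this shows that $\Theta\in L^1(X)$.

Suppose that a segment charged to $\tau$ meets $B(0,r)$ at a point $t$. Then $\tau^+$ contains every lattice point of $B(t,2s_\tau)$. If $s_\tau\ge r$, it follows that $0\in\tau^+$. There are only $\Theta(x)<\infty$ such tubes, so the segments charged to them number at most some finite $n(x)$, independent of $r$. If $s_\tau<r$, then $\tau^+$ contains at least $s_\tau^d$ points of $B(0,3r)$. Consequently
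\[
N(0,r)\le n(x)+3^d\sum_{|v|\le3r}\Theta(T^vx),
\]
and the maximal inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem: volume}
There is an adapted family of volume preserving diffeomorphisms $H\colon\Rb^d\to\Rb^d$ that are uniformly bi-Lipschitz.
\end{lemma}

\begin{proof}
\emph{Step 1: a variable scale.}
By Lemma~\ref{lem: routing}, there are a constant $\Lambda$ and a set $A$ of positive measure on which $N(0,r)\le\Lambda r^d$ for all $r\ge1$. The function
\[
\delta(t)=1+\tfrac1{100}\dist(t,A_x)
\]
is stationary and $\frac1{100}$-Lipschitz. Using a ball centered at a nearest point of $A_x$, we see that
\begin{equation}\label{eq: congestion}
N(t,a\delta(t))\le\Lambda(a+100)^d\delta(t)^d\qquad(t\in\Rb^d,\ a\ge1).
\end{equation}

Let $\mathcal P\subseteq\Zb^d$ be a stationary maximal set such that $|p-q|>\max(\delta(p),\delta(q))$ for distinct $p,q\in\mathcal P$, and write $\delta_p=\delta(p)$. The balls $B(p,\delta_p/2)$ are disjoint, and the balls $B(p,2\delta_p)$ cover $\Rb^d$. On $B(p,11\delta_p)$ we have $\delta_p/2\le\delta\le2\delta_p$, so the overlap of these larger balls is bounded in terms of $d$. If $B(q,3\delta_q)$ meets $B(p,3\delta_p)$, then it is contained in $B(p,11\delta_p)$.

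Fix a smooth function $\zeta\colon\Rb^d\to[0,1]$ that equals $1$ on $B(0,2)$ and is supported in $B(0,3)$. Dividing the functions $\zeta((t-p)/\delta_p)$ by their sum gives a stationary partition of unity $(\chi_p)_{p\in\mathcal P}$. It satisfies $|D^j\chi_p|\le C_d\delta_p^{-j}$ for $j=1,2$, and $\int\chi_p\ge\delta_p^d/C_d$.

\emph{Step 2: smoothing.}
Put $u=g-M$ and
\[
G(t)=Mt+\sum_p\chi_p(t)u(p).
\]
Since $\sum_p\chi_p=1$, this family is adapted, and
\begin{align*}
G(t)-g(t)&=\sum_p\chi_p(t)\,(u(p)-u(t)),\\
D^j(G-M)(t)&=\sum_pD^j\chi_p(t)\,(u(p)-u(t))\qquad(j=1,2).
\end{align*}
Hence, for a constant $C_0\ge3$ depending only on $d$,
\begin{equation}\label{eq: smoothing}
|G-g|\le C_0\eps\delta,\qquad\|DG-M\|\le C_0\eps,\qquad|D^2G|\le C_0\eps/\delta.
\end{equation}
Recall that $C_0\eps=1/K$. Thus $G$ is a $K$-bi-Lipschitz diffeomorphism, and
\begin{equation}\label{eq: inverses}
|G^{-1}(g(t))-t|\le K|g(t)-G(t)|\le\delta(t).
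\end{equation}
The stationary function $\rho=|\det DG|$ takes values in $[K^{-d},K^d]$, and $|D\rho|\le C/\delta$.

\emph{Step 3: decomposing $\rho-1$.}
Extend $f$ to a volume preserving bijection $F$ of $\Rb^d$ by setting $F(v+s)=f(v)+s$ for $v\in\Zb^d$ and $s\in[0,1)^d$. For $t=v+s$, let $\Gamma_t$ be the path with five segments
\[
t\longrightarrow v\longrightarrow c(v)\longrightarrow h(v)\longrightarrow g^{-1}(F(t))\longrightarrow G^{-1}(F(t)).
\]
The second and third segments form $\gamma_v$. The first and fourth have length at most $K$, and the last is controlled by \eqref{eq: inverses}. As $\delta\ge1$ is $\frac1{100}$-Lipschitz, it follows that if $\Gamma_t$ meets $B(p,3\delta_p)$, then $\gamma_v$ meets $B(p,(K+5)\delta_p)$. By \eqref{eq: congestion}, the set of such $t$ has volume at most $C\delta_p^d$.

For $p,q\in\mathcal P$, define
\[
a_{pq}=\int_{\Rb^d}\Bigl(\int_{\Gamma_t}\chi_q\,d\chi_p-\chi_p\,d\chi_q\Bigr)dt.
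\]
The $1$-form in the inner integral has size at most $C/\delta_p$ and is supported in $B(p,3\delta_p)$. So the inner integral is bounded by $C$, and $|a_{pq}|\le C\delta_p^d$. Also, $a_{pq}=-a_{qp}$, and $a_{pq}=0$ unless the supports of $\chi_p$ and $\chi_q$ meet. Summing over $q$ and using that $F$ preserves volume, we obtain
\[
\sum_qa_{pq}=\int_{\Rb^d}\bigl(\chi_p(G^{-1}(F(t)))-\chi_p(t)\bigr)\,dt=\int_{\Rb^d}\chi_p\,(\rho-1).
\]
It follows that the smooth functions
\[
b_p=\chi_p\,(\rho-1)-\frac12\sum_qa_{pq}\Bigl(\frac{\chi_p}{\int\chi_p}+\frac{\chi_q}{\int\chi_q}\Bigr)
\]
have integral zero. By antisymmetry, $\sum_pb_p=\rho-1$. Moreover $b_p$ is supported in $B(p,11\delta_p)$, with $|b_p|\le C$ and $|Db_p|\le C/\delta_p$.

\emph{Step 4: Moser's method.}
A smooth function $b$ of integral zero supported in $[-1,1]^d$ is the divergence of an explicit smooth vector field supported in the same cube, whose $C^1$ norm is at most $C_d\|b\|_{C^1}$. To see this, fix a smooth function $\vartheta$ of integral one supported in $[-1,1]$, and put
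\[
b^{(j)}(t)=\vartheta(t_1)\cdots\vartheta(t_j)\int b(s_1,\dots,s_j,t_{j+1},\dots,t_d)\,ds_1\cdots ds_j.
\]
Then $b^{(0)}=b$ and $b^{(d)}=0$. Take as the $j$-th component the compactly supported primitive of $b^{(j-1)}-b^{(j)}$ in the variable $t_j$.

Rescale this construction, apply it to each $b_p$, and add up the results. This gives a stationary smooth vector field $V$ with
\[
\Div V=\rho-1,\qquad|V|\le C\delta,\qquad|DV|\le C.
\]
For $0\le s\le1$, put $\rho_s=1-s+s\rho$ and $Y_s=-V/\rho_s$. Since $|V||D\rho|\le C$, the fields $Y_s$ are uniformly Lipschitz. Their flow $(\Phi_s)_{0\le s\le1}$, with $\Phi_0=\id$, therefore exists and consists of uniformly bi-Lipschitz diffeomorphisms. The identity $\partial_s\rho_s+\Div(\rho_sY_s)=0$ shows that $(\rho_s\circ\Phi_s)\det D\Phi_s$ does not depend on $s$, so it equals $1$. Hence $H=G\circ\Phi_1$ preserves volume. It is adapted because $G$ is adapted and $\Phi_1-\id$ is stationary.
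\end{proof}

The passage from a flow to a bijection in the next proof follows \cite{MU17}.

\begin{lemma}\label{lem: rounding}
There is an adapted family of bijections $k\colon\Zb^d\to\Zb^d$ with $|k-H|\le C$.
\end{lemma}

\begin{proof}
If $d=1$, then $H$ is an isometry and we take $k(v)=\lfloor H(v)\rfloor$. Assume that $d\ge2$.

For $w\in\Zb^d$, put $q(w)=\lfloor H^{-1}(w)\rfloor$, rounding each coordinate. Let $I=[0,1)^d$ and let $m(v,w)$ be the volume of $(v+I)\cap H^{-1}(w+I)$. The matrix $m$ is doubly stochastic, and $m(v,w)=0$ unless $|v-q(w)|\le C$. Send the amount $m(v,w)$ from $v$ to $q(w)$, along the lattice path that adjusts the coordinates one after another. The result is a bounded stationary flow with divergence $1-\#q^{-1}(v)$ at $v$. By Lemma~\ref{lem: MU}, there is a bounded stationary integer-valued flow $\psi$ with the same divergence.

Partition $\Zb^d$ into the Euclidean Voronoi cells of a stationary maximal $R$-separated set. Each cell has diameter at most $C_dR$, has at least $R^d/C_d$ points, and consists of the lattice points of a convex set. By convexity, a line contains at most two edges leaving a given cell, so at most $C_dR^{d-1}$ edges leave it in total. Fix $R$ so large that the sum of $|\psi|$ over the edges leaving any cell is smaller than the number of its points.

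Let $\psi(Q,Q')$ be the total flow from a cell $Q$ to another cell $Q'$. Whenever it is positive, assign $\psi(Q,Q')$ points of $Q$ to $Q'$, using no point twice. Assign the remaining points of $Q$ to $Q$ itself. The number of points assigned to $Q$ is then
\[
\#Q-\sum_{Q'\ne Q}\psi(Q,Q')=\#Q-\sum_{v\in Q}\bigl(1-\#q^{-1}(v)\bigr)=\#q^{-1}(Q).
\]
Let $k$ map these points onto $q^{-1}(Q)$, preserving the lexicographic order. This defines an adapted family of bijections. Since $|q(k(v))-v|\le C$ and $H$ is Lipschitz, we have $|k(v)-H(v)|\le C$.
\end{proof}

\begin{theorem}\label{thm: main with U}
For every $\eta>0$ there is $U\in[T]$ that is a bounded orbit equivalence from $T$ to $S$ and satisfies $\mu\{x:Ux\ne x\}<\eta$.
\end{theorem}

\begin{proof}
The bijections $k_x$ of Lemma~\ref{lem: rounding} lie at bounded distance from uniformly bi-Lipschitz maps, so they are uniformly bi-Lipschitz. By \eqref{eq: U and k}, they define a bounded orbit equivalence $U_0\in[T]$ from $T$ to $S$.

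By the Rokhlin lemma, $U_0^{-1}$ agrees outside a set of measure $\eta/2$ with an element of $[T]$ all of whose cycles are finite. Replace this element by the identity on its cycles of sufficiently large $d_S$-diameter. We get $U_1\in[T]$ that moves points a bounded $d_S$-distance and agrees with $U_0^{-1}$ outside a set of measure less than $\eta$. Take $U=U_1U_0$.
\end{proof}

\begin{remark}
For $d=1$ the maps $k_x$ are isometries, so the argument recovers Theorem~\ref{thm: Belinskaya}.
\end{remark}

\section{Odometers and generic actions}\label{sec: odometers}

In this section $d\ge2$. We construct an orbit equivalence with the universal odometer by successive rearrangements inside Rokhlin towers. This general scheme is familiar from \cite{FF86,KR02,KL24}. What makes it converge in $L^1$ is Lemma~\ref{lem: shift}, which is false for $d=1$.

\begin{definition}
Permutations of $[N]^d$ are extended to $\Zb^d$ by the identity. The \emph{variation} of a finitely supported permutation $\pi$ of $\Zb^d$ is
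\[
\var(\pi)=\sum_{\Zb^d}\bigl(|\nabla(\pi-\id)|+|\nabla(\pi^{-1}-\id)|\bigr).
\]
\end{definition}

Variation is subadditive for products of permutations with disjoint supports. If $\sigma$ moves every point by at most $H$, then
\begin{equation}\label{eq: composition}
\var(\pi\sigma)\le\var(\sigma)+C_H\var(\pi),
\end{equation}
with $C_H\ge1$ depending only on $d$ and $H$. To check this, write
\begin{align*}
\pi\sigma-\id&=(\pi-\id)\circ\sigma+(\sigma-\id),\\
(\pi\sigma)^{-1}-\id&=(\sigma^{-1}-\id)\circ\pi^{-1}+(\pi^{-1}-\id).
\end{align*}
Each increment of $(\pi-\id)\circ\sigma$ at $v$ is at most the sum of $|\nabla(\pi-\id)|$ over $B(v,H+1)$. For $(\sigma^{-1}-\id)\circ\pi^{-1}$, the edges $\{v,v+e_i\}$ on which $\pi^{-1}$ is a translation contribute at most $\sum|\nabla(\sigma^{-1}-\id)|$ in total. There are at most $\var(\pi)$ other edges, and each contributes at most $2H$.

\begin{lemma}\label{lem: shift}
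Let $a\in\Zb^d$ and $\eta>0$. For all large $N$ there is a permutation $\pi$ of $[N]^d$ such that $\var(\pi)\le\eta N^d$ and $\pi(v)=v+a$ for all but $\eta N^d$ points of $[N]^d$. It can be chosen with $|\pi-\id|$ bounded independently of $N$.
\end{lemma}

\begin{proof}
By \eqref{eq: composition}, induction and symmetry, it is enough to treat $a=e_1$. Fix a large integer $J$. Let $c\colon\Zb\to\Zb$ be the $J^2$-periodic function equal to $1-J$ on $[J]$ and to $1$ on $[J^2]\setminus[J]$. Consider the shear $v\mapsto v+c(v_2)e_1$ on each rectangle
\[
[N]\times(jJ^2+[J^2])\times\{z\}\subseteq[N]^d,\qquad j\in\Zb,\ z\in[N]^{d-2}.
\]
At each end of the rectangle, $J^2-J$ points are pushed out and $J^2-J$ sites are vacated. Send the former to the latter in any order, and fix the points that lie in no rectangle.

The resulting permutation $\pi$ moves points by at most $J^2$. At distance more than $J^2$ from the complement of $[N]^d$, we have $\pi^{\pm1}(v)=v\pm c(v_2)e_1$. The function $c$ has two jumps of size $J$ per period, so $\var(\pi)\le4N^d/J+O_J(N^{d-1})$. The number of points with $\pi(v)\ne v+e_1$ is at most $N^d/J+O_J(N^{d-1})$.
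\end{proof}

\begin{definition}
Let $T$ be an action and $P$ a measurable map from $X$ to a finite set. Put
\[
m_N^P(x,y)=N^{-d}\min_\pi\Bigl(\var(\pi)+\#\{v\in[N]^d:P(T^{\pi(v)}x)\ne P(T^vy)\}\Bigr),
\]
where $\pi$ ranges over the permutations of $[N]^d$. We call $T$ \emph{rearrangeable} if $\inf_N\iint m_N^P\,d\mu\,d\mu=0$ for every $P$.
\end{definition}

Subdividing a cube shows that $\iint m_{jN}^P\le\iint m_N^P$ for all $j\ge1$. We may therefore take $N$ to be an arbitrarily large multiple of any given integer.

\begin{lemma}\label{lem: examples}
Ergodic actions with discrete spectrum are rearrangeable. The free ergodic rearrangeable actions on a non-atomic standard probability space form a dense $G_\delta$ set in the weak topology.
\end{lemma}

\begin{proof}
An ergodic action with discrete spectrum has the form $T^vx=x+\iota(v)$, where $X$ is a compact metrizable abelian group and $\iota\colon\Zb^d\to X$ is a homomorphism with dense image. Given $P$ and $\eta$, choose a neighborhood $O$ of $0$ such that $\mu\{x:P(x+z)\ne P(x)\}<\eta$ for $z\in O$. Choose a finite set $F\subseteq\Zb^d$ with $\iota(F)+O=X$, and then $N$ for which Lemma~\ref{lem: shift} applies to every $a\in F$. If $z\in\iota(a)+O$, the permutation associated with $a$ shows that $\int m_N^P(x,x+z)\,d\mu(x)\le3\eta$. Integrating over $z$ proves the first assertion.

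The number $\iint m_N^P$ depends continuously on the distribution of $(P\circ T^v)_{v\in[N]^d}$, and hence on $T$. Replacing $P$ by $P'$ changes it by at most $2\mu\{P\ne P'\}$, so it suffices to test countably many $P$. Rearrangeability is thus a $G_\delta$ condition, as are freeness and ergodicity. Density follows from the first assertion, since the conjugates of a free ergodic action are dense by the Rokhlin lemma (see \cite{FW04}).
\end{proof}

\begin{theorem}\label{thm: rearrangeable}
Every free ergodic rearrangeable action $T$ is boundedly orbit equivalent to the universal $\Zb^d$-odometer.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm: A}, an integrable orbit equivalence is enough. For free actions $T',T''$ with the same orbits, put
\[
\Delta(T',T'')=\sum_i\int(d_{T'}+d_{T''})(T'^{\,e_i}x,T''^{\,e_i}x)\,d\mu(x).
\]
Suppose that $T''=UT'U^{-1}$, where $Ux=T'^{\,u(x)}x$ and $U^{-1}x=T'^{\,u'(x)}x$. Then a direct computation gives
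\begin{equation}\label{eq: Delta}
\Delta(T',T'')=\int\bigl(|\nabla_{T'}u|+|\nabla_{T'}u'|\bigr)\,d\mu.
\end{equation}

Fix a refining sequence of finite partitions $P_n$ that generates the $\sigma$-algebra. Stage $n$ of the construction consists of the following data.
\begin{enumerate}[(i)]
\item A conjugate $T_n$ of $T$ by an element of $[T]$, and an integer $L_n$ with $L_n^{-1}d_T\le d_{T_n}\le L_nd_T$. We put $\eta_n=2^{-n}(3L_n)^{-d}$.
\item A multiple $q_n$ of $n!$, and a multiple $H_n$ of $q_n$ so large that Lemma~\ref{lem: shift} holds on $[H_n]^d$ with $\eta=\eta_n$ for all $a\in[q_n]^d$.
\item A Rokhlin tower for $T_n$ of shape $[H_n]^d$ and measure greater than $1-\eta_n$.
\end{enumerate}
Let $p_n\colon X\to(\Zb/q_n\Zb)^d$ be the level in this tower modulo $q_n$, with $p_n=0$ off the tower. We start from $T_0=T$ and $L_0=q_0=1$.

\emph{The inductive step.}
Let $P$ record the atom of $P_{n+1}$ and the value of $p_n$. Put $\eps=\eta_n/C_{H_n}$, with $C_{H_n}$ as in \eqref{eq: composition}. The action $T_n$ is rearrangeable, and we compute $m_N=m_N^P$ with respect to it. Choose a multiple $N$ of $(n+1)q_n$ with $\iint m_N<\eps$ and $2dH_n/N<\eta_n$.

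In the $T_n$-orbit of a point $y$, the tower appears as a disjoint family of cubes $b+[H_n]^d$. On average over $y$, those contained in $[N]^d$ leave a proportion less than $2\eta_n$ of $[N]^d$ uncovered. By Markov's inequality we can fix $y$ for which this proportion is less than $6\eta_n$ and $\int m_N(x,y)\,d\mu(x)<3\eps$. On each of these cubes, apply Lemma~\ref{lem: shift} with $a\equiv b\pmod{q_n}$. Together they give a permutation $\sigma$ of $[N]^d$ that moves points by at most $H_n$, has $\var(\sigma)\le\eta_nN^d$, and satisfies
\begin{equation}\label{eq: aligned}
p_n(T_n^{\sigma(v)}y)\equiv v\pmod{q_n}
\end{equation}
for all but $7\eta_nN^d$ points $v\in[N]^d$.

Put $q_{n+1}=N$ and $L_{n+1}=(2N+1)L_n$. This determines $\eta_{n+1}$, so we can choose $H_{n+1}$ as in (ii). Take a tower for $T_n$ of shape $[H_{n+1}]^d$ and measure greater than $1-\eta_{n+1}$. Cutting it into cubes of side $N$ presents it as a tower of shape $[N]^d$ over a base $Z$. Since the sets $T_n^vZ$ with $v\in[N]^d$ are disjoint, we may translate the whole tower so that
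\[
N^d\int_Zm_N(x,y)\,d\mu(x)<3\eps.
\]
For $x\in Z$, let $\pi_x$ attain the minimum in $m_N(x,y)$. Define $U$ to be the identity off the tower and
\[
UT_n^vx=T_n^{\pi_x\sigma(v)}x\qquad(x\in Z,\ v\in[N]^d).
\]
Put $T_{n+1}=UT_nU^{-1}$. As $U$ moves points by at most $N$ in the metric $d_{T_n}$, property (i) holds. For (iii), take the image under $U$ of the tower of shape $[H_{n+1}]^d$. Then $p_{n+1}(UT_n^vx)=v$ for $x\in Z$ and $v\in[N]^d$.

By \eqref{eq: Delta} and \eqref{eq: composition},
\begin{equation}\label{eq: small step}
\Delta(T_n,T_{n+1})\le\int_Z\var(\pi_x\sigma)\,d\mu(x)\le\eta_n+3C_{H_n}\eps=4\eta_n.
\end{equation}
The points $UT_n^vx$ at which $P$ differs from $P(T_n^{\sigma(v)}y)$ form a set of measure less than $3\eps$. Combining this with \eqref{eq: aligned}, we find that outside a set of measure $11\eta_n$,
\begin{equation}\label{eq: compatible}
p_{n+1}\equiv p_n\pmod{q_n},\qquad\text{and $p_{n+1}$ determines the atom of $P_{n+1}$.}
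\end{equation}

\emph{The limit.}
By (i) and \eqref{eq: small step},
\[
\sum_n\int d_T(T_n^{e_i}x,T_{n+1}^{e_i}x)\,d\mu(x)<\infty.
\]
By the Borel--Cantelli lemma, each sequence $T_n^vx$ is eventually constant. The limits define a p.m.p.\ action $S$ with $\int d_T(x,S^{e_i}x)\,d\mu<\infty$.

For the other direction, fix $i$ and write $T^{e_i}x=T_n^{\beta_n(x)}x$, so that $|\beta_n|\le L_n$. The cocycle identity along a lattice path from $0$ to $\beta_n(x)$ gives
\[
|\beta_{n+1}(x)-\beta_n(x)|\le\sum_{|v|\le L_n}\sum_jd_{T_{n+1}}\bigl(T_n^{e_j}T_n^vx,\,T_{n+1}^{e_j}T_n^vx\bigr).
\]
Hence $\|\beta_{n+1}-\beta_n\|_1\le4(3L_n)^d\eta_n=4\cdot2^{-n}$. So $\beta_n(x)$ is eventually equal to $\beta(x)$ for an integrable function $\beta$, and $T^{e_i}x=S^{\beta(x)}x$.

It remains to identify $S$. By \eqref{eq: compatible}, for fixed $n$ the sequence $p_j\bmod q_n$ is almost surely eventually constant. Its limit $\bar p_n$ satisfies $\mu\{\bar p_n\ne p_n\}\to0$. We have $p_j(T_j^{e_i}x)=p_j(x)+e_i$ outside a set of measure $\eta_j+1/H_j$, and therefore $\bar p_n(S^{e_i}x)=\bar p_n(x)+e_i$ almost everywhere. Thus $(\bar p_n)_n$ is a factor map from $S$ to the universal odometer, and in particular $S$ is free. By the second part of \eqref{eq: compatible}, the maps $\bar p_n$ generate the $\sigma$-algebra, so this factor map is an isomorphism.
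\end{proof}

\section{Optimality}\label{sec: optimal}

Fix $d\ge2$ and a non-decreasing sublinear function $\omega$. We will build an extension of an odometer with few bounded self-equivalences, in the spirit of \cite{FR92}, and deform it by permuting digits, in the spirit of \cite{Cor25}. As in \cite{NP25}, the permutations fix the endpoints, which keeps the cocycles $\omega$-integrable.

For $n\ge1$, let $\mathcal W_{n-1}$ be an alphabet with $(4(2n+1)^d)^{3\cdot2^n}$ letters.

\begin{lemma}\label{lem: code}
Let $n\ge1$. For all large $m$, one can assign to each $w\in\mathcal W_n$ a pattern $w(\cdot)\colon[m]^d\to\mathcal W_{n-1}$ with the following property. Suppose that $w,w'\in\mathcal W_n$, that $I\subseteq[m]^d$, and that $\psi\colon I\to[m]^d$ is injective and $n$-Lipschitz, with
\[
w(i)=w'(\psi(i))\quad\text{and}\quad(w,i)\ne(w',\psi(i))\qquad\text{for all }i\in I.
\]
Then $\#I\le2^{-n}m^d$.
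\end{lemma}

\begin{proof}
Choose all the letters $w(i)$ independently and uniformly. Each $\psi$ extends to an $n$-Lipschitz self-map of $[m]^d$, by truncating its McShane extension. Such a map is determined by one value and its increments along a spanning tree. So there are at most $2^{m^d}m^d(2n+1)^{dm^d}$ pairs $(I,\psi)$.

Fix $w,w',I,\psi$ with $\#I>2^{-n}m^d$ and $(w,i)\ne(w',\psi(i))$ for all $i\in I$. Each of the pairs $\{(w,i),(w',\psi(i))\}$ meets at most two others, so at least a third of them are mutually disjoint. The probability that all the required equalities hold is therefore at most
\[
(\#\mathcal W_{n-1})^{-2^{-n}m^d/3}=(4(2n+1)^d)^{-m^d}.
\]
The total probability of failure is at most $(\#\mathcal W_n)^2m^d2^{-m^d}$, which tends to $0$.
\end{proof}

Put $\ell_n=2^{n+4}$. Choose integers $m_n\ge2$ large enough for Lemma~\ref{lem: code}, first for all even $n$ and then for odd $n$. Writing $L_n=m_1\cdots m_n$ and $L_0=1$, we require for every even $n$ that
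\begin{enumerate}[I.]
\item $\ell_n^2$ divides $m_n$, and $m_n\ge2^{\ell_n^2+1}\ell_n^6$;
\item $\omega(L_n)/L_{n-1}\le2^{-n}$.
\end{enumerate}
Condition II holds once $m_{n-1}$ is large, because $m_n$ is already fixed and $\omega$ is sublinear. Fix the corresponding patterns, and consider the non-empty compact space
\[
X=\bigl\{(w_n,i_n)_{n\ge1}:w_n\in\mathcal W_n,\ i_n\in[m_n]^d,\ w_n=w_{n+1}(i_{n+1})\bigr\}.
\]
The \emph{$n$-block} of $x$ is the set of points with the same coordinates as $x$ in all places after the $n$-th. It is parametrized by the digits $i_1,\dots,i_n$, and $w_n$ is constant on it. Let $\mathcal R$ be the relation of lying in a common block. This is the orbit relation of a continuous action of the locally finite group $\bigoplus_n(\Zb/m_n\Zb)^d$, by addition on the digits. It therefore has an ergodic invariant probability measure $\mu$. Under $\mu$ the digits are independent and uniform.

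For even $n$, reorder $[m_n]$ by taking out the positive multiples of $\ell_n^2$ and reinserting them just before the last element. Let $\pi_n(j)$ be the new position of $j$. Then $\pi_n$ fixes $0$ and $m_n-1$, and
\[
\pi_n(j)=j-\lfloor j/\ell_n^2\rfloor\qquad\text{if }\ell_n^2\nmid j\text{ and }j<m_n-1.
\]
We let $\pi_n$ act on $[m_n]^d$ through the first coordinate.

\begin{definition}
Let $\Omega$ be the set of sequences $\theta\in\{0,1\}^{\Nb}$ that vanish at odd indices. For $\theta\in\Omega$, put
\[
\pos_n^\theta(x)=\sum_{k\le n}L_{k-1}\pi_k^{\theta_k}(i_k),
\]
where $\pi_k^0=\id$ for all $k$. This maps each $n$-block bijectively onto $[L_n]^d$. We define $S_\theta^vx$ to be the point of the $n$-block of $x$ at position $\pos_n^\theta(x)+v$, for any $n$ such that this position lies in $[L_n]^d$.
\end{definition}

Such an $n$ exists almost surely, because $\pos_n^\theta$ is uniformly distributed, and the result does not depend on $n$. Each $S_\theta$ is thus a free ergodic action with orbit relation $\mathcal R$. We write $d_\theta$ for its orbit metric, and $S_0$ and $d_0$ when $\theta$ is the zero sequence.

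For even $n$, call $x$ \emph{$n$-good} if the first coordinate $j$ of $i_n$ satisfies
\[
m_n/\ell_n\le j<m_n-m_n/\ell_n\qquad\text{and}\qquad\dist(j,\ell_n^2\Zb)\ge\ell_n.
\]
This fails with probability at most $4/\ell_n$. The set $A$ of points that are $n$-good for all even $n$ therefore has measure at least $11/12$.

\begin{lemma}\label{lem: weak equivalence}
For all $\theta,\theta'\in\Omega$, the identity is an $\omega$-orbit equivalence and an even Kakutani equivalence from $S_\theta$ to $S_{\theta'}$. Moreover, $|d_\theta-d_0|\le d_0/48$ on pairs of points of $A$.
\end{lemma}

\begin{proof}
For $i\ge2$, the map $S_\theta^{e_i}$ does not depend on $\theta$. Let $n$ be the least index at which the first coordinate of the digit $i_n$ of $x$ differs from $m_n-1$. A given value of $n$ occurs with probability at most $1/L_{n-1}$, and $S_\theta^{e_1}x$ lies in the $n$-block of $x$. If $n$ is odd, then $S_\theta^{e_1}x$ does not depend on $\theta$, because the $\pi_k$ fix the endpoints. By condition II,
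\[
\int\omega\bigl(d_{\theta'}(x,S_\theta^{e_1}x)\bigr)\,d\mu\le\omega(1)+\sum_{n\text{ even}}\frac{\omega(L_n)}{L_{n-1}}<\infty.
\]

For even $n$, put $u_n(x)=L_{n-1}(\pi_n(i_n)-i_n)$. If $y=S_0^vx$, then $y=S_\theta^{v'}x$ with
\[
v'=v+\sum_{n\text{ even}}\theta_n\bigl(u_n(y)-u_n(x)\bigr).
\]
We claim that $|u_n(y)-u_n(x)|\le|v|/\ell_n$ when $x$ and $y$ are $n$-good. The left side is at most $L_n/\ell_n^2$, so we may assume that $|v|<L_n/\ell_n$. Then, since $x$ is $n$-good, the first coordinates of $\pos_n^0(y)$ and $\pos_n^0(x)$ differ by exactly $v_1$. Suppose that the first coordinates of the $n$-th digits are separated by $s$ multiples of $\ell_n^2$. Then the left side equals $sL_{n-1}$, while goodness gives $|v_1|\ge s\ell_nL_{n-1}$. This proves the claim.

Thus, for points that are $n$-good for all even $n\ge k$,
\[
|v'-v|\le\sum_{n<k,\ n\text{ even}}2L_n+|v|\sum_{n\ge k,\ n\text{ even}}\ell_n^{-1}.
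\]
Taking $k=2$ gives the last assertion of the lemma. Taking $k$ large, for both $\theta$ and $\theta'$, gives even Kakutani equivalence.
\end{proof}

The permutation $\pi_n$ changes volume only slightly, but it does so across very many scales. The next lemma shows that no element of the full group can compensate for this.

\begin{lemma}\label{lem: obstruction}
If $\theta$ and $\theta'$ differ in infinitely many places, then no element of the full group of $\mathcal R$ is a bounded orbit equivalence from $S_\theta$ to $S_{\theta'}$.
\end{lemma}

\begin{proof}
We use Definition~\ref{def: adapted}, which does not require integrability, with $T=S_\theta$ and $S=S_{\theta'}$. If the lemma fails, there is an adapted family $k$ of $\Lambda$-bi-Lipschitz bijections of $\Zb^d$, for some $\Lambda\ge2$. By Lemma~\ref{lem: weak equivalence}, $f_x$ is $2$-Lipschitz on $A_x$. Let $g_x$ be the McShane extension of $f_x|_{A_x}$, and put $W(x)=|k_x(0)-g_x(0)|$. Then
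\[
W(T^vx)=|k_x(v)-g_x(v)|\le W(x)+2\Lambda|v|.
\]
For $r\in\{1,2,4,\dots\}$, define
\[
E_r(x)=r^{-d-1}\sum_{|v|\le2\Lambda r}\bigl(W1_{\{W\le5\Lambda^2r\}}\bigr)(T^vx).
\]
The function $\sum_r(W/r)1_{\{W\le5\Lambda^2r\}}$ is bounded. Hence $\sum_rE_r$ is integrable, and so it is finite almost everywhere.

Fix $x\in A$ such that $\sum_rE_r(x)<\infty$ and such that, for all large even $n$, the point $\pos_n^\theta(x)$ is at distance at least $3L_n/\ell_n$ from the complement of $[L_n]^d$. The second condition holds almost surely by the Borel--Cantelli lemma. Note that $g_x(0)=0$. Let $n$ be large with $\theta_n\ne\theta_n'$. Let $M_n$ be the linear map that multiplies the first coordinate by $(1-\ell_n^{-2})^{\theta_n'-\theta_n}$ and preserves the others.

If $T^vx$ lies in $A$ and in the $n$-block of $x$, the formula for $\pi_n$ gives $|f_x(v)-M_nv|\le CL_{n-1}$. Every point of $B(0,L_n/\ell_n)$ is within distance $C\ell_nL_{n-1}$ of such a $v$. Indeed, consecutive good values of the $n$-th digit are at most $2\ell_n$ apart, the earlier digits can be chosen good, and the later ones are those of $x$. Since $g_x$ is Lipschitz, it follows that
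\begin{equation}\label{eq: affine}
|g_x(v)-M_nv|\le C\ell_nL_{n-1}\qquad\text{for }|v|\le L_n/\ell_n.
\end{equation}

Let $r$ be a power of $2$ between $\ell_n^4L_{n-1}$ and $L_n/\ell_n^2$. By condition I there are at least $\ell_n^2$ such $r$. As $n$ is large, we have $r\ge W(x)=|k_x(0)|$ and $2\Lambda r\le L_n/\ell_n$. Put $\zeta(t)=\max(0,1-|t|)$. Because $k_x$ is a bijection, comparison with Riemann sums gives
\begin{align*}
r^{-d}\sum_v\zeta(k_x(v)/r)&=\textstyle\int\zeta+O(1/r),\\
r^{-d}\sum_v\zeta(M_nv/r)&=(\det M_n)^{-1}\textstyle\int\zeta+O(1/r).
\end{align*}
Only the points with $|v|\le2\Lambda r$ contribute to either sum, and for these $W(T^vx)\le5\Lambda^2r$. Subtracting and using \eqref{eq: affine}, we obtain
\[
\ell_n^{-2}\textstyle\int\zeta\le E_r(x)+C\ell_nL_{n-1}/r\le E_r(x)+C\ell_n^{-3}.
\]
For large $n$, the sum of $E_r(x)$ over this range of $r$ is therefore at least $\frac12\int\zeta$. There are infinitely many such ranges, and they are disjoint. This contradicts the choice of $x$.
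\end{proof}

Write $\xi_n(x)=(w_k,i_k)_{k\le n}$.

\begin{lemma}\label{lem: local rigidity}
For every $\Lambda\ge1$ there is $n_0$ with the following property. Let $\theta,\theta'\in\Omega$, and let $\phi$ be an orbit equivalence from $S_\theta$ to $S_{\theta'}$ that is $\Lambda$-bi-Lipschitz on orbits. If $\xi_{n_0}\circ\phi=\xi_{n_0}$ on a set of measure at least $1/2$, then $\phi$ belongs to the full group of $\mathcal R$.
\end{lemma}

\begin{proof}
Here constants depend only on $d$ and $\Lambda$. The set $E=A\cap\phi^{-1}(A)$ has measure at least $5/6$. By Lemma~\ref{lem: weak equivalence}, $\phi$ is $2\Lambda$-bi-Lipschitz for $d_0$ on the intersection of $E$ with each orbit. Put $G_n=\{x\in E:\xi_n(\phi(x))=\xi_n(x)\}$. We claim that
\begin{equation}\label{eq: loss}
\mu(G_{n-1}\setminus G_n)\le C2^{-n}\qquad\text{for }n\ge5\Lambda.
\end{equation}

Fix an $n$-block $b$, on which $w_n=w$. The set $\phi(E\cap b)$ has $d_0$-diameter at most $2\Lambda L_n$, so it meets at most $C$ of the $n$-blocks. Let $b'$ be one of them, on which $w_n=w'$. Let $I$ be the set of $n$-th digits of the points of $b\cap\phi^{-1}(b')\cap(G_{n-1}\setminus G_n)$. For $i\in I$, pick such a point $x_i$ with $n$-th digit $i$, and let $\psi(i)$ be the $n$-th digit of $\phi(x_i)$.

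Since $x_i\in G_{n-1}$, we have $w(i)=w'(\psi(i))$. Since $x_i\notin G_n$, we have $(w,i)\ne(w',\psi(i))$. Within an $n$-block, $d_0/L_{n-1}$ differs by at most $1$ from the distance between the $n$-th digits. It follows that $\psi$ is $5\Lambda$-Lipschitz and at most $C$-to-one. Restricting $\psi$ to a largest set on which it is injective and applying Lemma~\ref{lem: code}, we get $\#I\le C2^{-n}m_n^d$. Summing over $b'$ shows that $G_{n-1}\setminus G_n$ occupies a proportion at most $C2^{-n}$ of $b$. This proves \eqref{eq: loss}.

Choose $n_0\ge5\Lambda$ with $\sum_{n>n_0}C2^{-n}<1/3$. The hypothesis gives $\mu(G_{n_0})\ge1/3$, so $\bigcap_nG_n$ has positive measure. On this set $\phi(x)=x$. The set of $x$ with $(x,\phi(x))\in\mathcal R$ is invariant, and is therefore conull.
\end{proof}

\begin{theorem}\label{thm: optimal}
The actions $S_\theta$, for $\theta\in\Omega$, are pairwise $\omega$-orbit equivalent and evenly Kakutani equivalent. They fall into continuum many integrable orbit equivalence classes.
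\end{theorem}

\begin{proof}
The first assertion is Lemma~\ref{lem: weak equivalence}. For the second, by Theorem~\ref{thm: A} it suffices to show that a bounded orbit equivalence class contains $S_\theta$ for only countably many $\theta$.

Suppose instead that, for uncountably many $\theta$, there is a bounded orbit equivalence $\phi_\theta$ from one fixed action to $S_\theta$. After passing to an uncountable subfamily, we may assume that the $\phi_\theta$ have a common bi-Lipschitz constant $\Lambda$, and that any two of the indices differ in infinitely many places. Take $n_0$ from Lemma~\ref{lem: local rigidity} for $\Lambda^2$. Since the measure algebra is separable, there are $\theta\ne\theta'$ such that $\xi_{n_0}\circ\phi_\theta$ and $\xi_{n_0}\circ\phi_{\theta'}$ agree on a set of measure at least $1/2$. Then $\phi_{\theta'}\phi_\theta^{-1}$ lies in the full group by Lemma~\ref{lem: local rigidity}, contradicting Lemma~\ref{lem: obstruction}.
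\end{proof}

Theorems~\ref{thm: A} and~\ref{thm: C} show that $L^1$ is the exact threshold for boundedness in higher rank, just as it is for $\Zb$. The nilpotent counterexamples mentioned in the introduction involve two groups that are not quasi-isometric, so they leave the following case open.

\begin{problem}
Are integrably orbit equivalent free ergodic actions of the discrete Heisenberg group boundedly orbit equivalent?
\end{problem}

\begin{thebibliography}{DKLMT22}

\bibitem[AF84]{AF84} E.~Acerbi and N.~Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. \textbf{86} (1984).

\bibitem[Aus16]{Aus16} T.~Austin, \emph{Behaviour of entropy under bounded and integrable orbit equivalence}, Geom. Funct. Anal. \textbf{26} (2016).

\bibitem[Bel68]{Bel68} R.~M. Belinskaya, \emph{Partitions of Lebesgue space in trajectories defined by ergodic automorphisms}, Funct. Anal. Appl. \textbf{2} (1968).

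\bibitem[BK98]{BK98} D.~Burago and B.~Kleiner, \emph{Separated nets in Euclidean space and Jacobians of biLipschitz maps}, Geom. Funct. Anal. \textbf{8} (1998).

\bibitem[CJLMT23]{CJLMT23} A.~Carderi, M.~Joseph, F.~Le~Ma\^itre, and R.~Tessera, \emph{Belinskaya's theorem is optimal}, Fund. Math. \textbf{263} (2023).

\bibitem[Cor25]{Cor25} C.~Correia, \emph{Odomutants and flexibility results for quantitative orbit equivalence}, arXiv:2504.02021.

\bibitem[CP26]{CP26} C.~Correia and S.~Petrakos, \emph{Quantitative orbit equivalence for rank-one systems}, arXiv:2609.24820.

\bibitem[dJR84]{dJR84} A.~del Junco and D.~J. Rudolph, \emph{Kakutani equivalence of ergodic $\Zb^n$ actions}, Ergodic Theory Dynam. Systems \textbf{4} (1984).

\bibitem[DKLMT22]{DKLMT22} T.~Delabie, J.~Koivisto, F.~Le~Ma\^itre, and R.~Tessera, \emph{Quantitative measure equivalence between amenable groups}, Ann. H. Lebesgue \textbf{5} (2022).

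\bibitem[DLIT25]{DLIT25} T.~Delabie, C.~Llosa Isenrich, and R.~Tessera, \emph{$L^p$ measure equivalence of nilpotent groups}, arXiv:2505.17865.

\bibitem[Dye59]{Dye59} H.~A. Dye, \emph{On groups of measure preserving transformations. I}, Amer. J. Math. \textbf{81} (1959).

\bibitem[FF86]{FF86} A.~Fieldsteel and N.~A. Friedman, \emph{Restricted orbit changes of ergodic $\Zb^d$-actions to achieve mixing and completely positive entropy}, Ergodic Theory Dynam. Systems \textbf{6} (1986).

\bibitem[FR92]{FR92} A.~Fieldsteel and D.~J. Rudolph, \emph{An ergodic transformation with trivial Kakutani centralizer}, Ergodic Theory Dynam. Systems \textbf{12} (1992).

\bibitem[FW04]{FW04} M.~Foreman and B.~Weiss, \emph{An anti-classification theorem for ergodic measure preserving transformations}, J. Eur. Math. Soc. \textbf{6} (2004).

\bibitem[Gus60]{Gus60} W.~Gustin, \emph{Boxing inequalities}, J. Math. Mech. \textbf{9} (1960).

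\bibitem[Haj96]{Haj96} P.~Haj{\l}asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. \textbf{5} (1996).

\bibitem[Jia26]{Jia26} C.~Jiao, \emph{Sharp iterated-logarithmic thresholds for quantitative measure and orbit equivalence between integer lattices}, arXiv:2609.15816.

\bibitem[KL24]{KL24} D.~Kerr and H.~Li, \emph{Entropy, virtual Abelianness and Shannon orbit equivalence}, Ergodic Theory Dynam. Systems \textbf{44} (2024).

\bibitem[KR02]{KR02} J.~W. Kammeyer and D.~J. Rudolph, \emph{Restricted orbit equivalence for actions of discrete amenable groups}, Cambridge University Press, 2002.

\bibitem[KST99]{KST99} A.~S. Kechris, S.~Solecki, and S.~Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. \textbf{141} (1999).

\bibitem[McM98]{McM98} C.~T. McMullen, \emph{Lipschitz maps and nets in Euclidean space}, Geom. Funct. Anal. \textbf{8} (1998).

\bibitem[Mos65]{Mos65} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965).

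\bibitem[MU17]{MU17} A.~S. Marks and S.~T. Unger, \emph{Borel circle squaring}, Ann. of Math. (2) \textbf{186} (2017).

\bibitem[NP25]{NP25} P.~Naryshkin and S.~Petrakos, \emph{Quantitative orbit equivalence for $\Zb$-odometers}, arXiv:2510.16749.

\bibitem[OW80]{OW80} D.~S. Ornstein and B.~Weiss, \emph{Ergodic theory of amenable group actions. I: The Rohlin lemma}, Bull. Amer. Math. Soc. (N.S.) \textbf{2} (1980).

\bibitem[Sha04]{Sha04} Y.~Shalom, \emph{Harmonic analysis, cohomology, and the large-scale geometry of amenable groups}, Acta Math. \textbf{192} (2004).

\bibitem[Slu26]{Slu26} K.~Slutsky, \emph{The analogue of Belinskaya's theorem for measure-preserving flows}, arXiv:2607.14444.

\bibitem[Xia03]{Xia03} Q.~Xia, \emph{Optimal paths related to transport problems}, Commun. Contemp. Math. \textbf{5} (2003).

\end{thebibliography}

\end{document}
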